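\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ro}{\mathrm{Ro}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Spin-down in Arbitrary Containers]{Spin-down of Rotating Incompressible Viscous Fluids in Arbitrary Containers}
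\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes equations, rotating fluids, spin-down, Ekman time, enhanced dissipation, long-time dynamics.}
\subjclass[2020]{35Q30, 76D05, 76U05, 35B40.}

\begin{document}

\begin{abstract}
We prove that rotation speeds up the decay of every Leray--Hopf weak solution of the three-dimensional Navier--Stokes equations in every bounded Lipschitz container with no-slip walls. The large scales of the flow decay on the Ekman time $(\nu\Omega)^{-1/2}$, as predicted by Greenspan and Howard. This holds whenever the Rossby number is at most of the order of the square root of the Ekman number, and it is sharp in every axisymmetric container. For the linearized equations, the energy of any given initial state decays on the same time. The total energy of the nonlinear flow decays at the exponential rate $\nu^{3/4}\Omega^{1/4}$ after an explicit delay, at any Reynolds number. Special solutions in a cylinder show that this last statement would be false with the Ekman rate. No boundary layer expansion is used. We test the equations with Poincar\'e waves of complex wave vector and with a helicity multiplier, both cut off at the wall.
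\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

We study how fast a viscous fluid, enclosed in a container that turns steadily about the vertical axis, comes to rest relative to the container. The container is a bounded domain $D\subset\R^3$ whose boundary is locally a Lipschitz graph. We choose the origin and the unit of length so that $D$ lies in the unit ball. In the rotating frame, the velocity $u$ and the pressure $p$ solve the Navier--Stokes equations (NSE)
\begin{equation}\label{NSE}
\partial_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p+\Omega Ju=0,\quad \dv u=0\ \text{ in } D,\qquad u=0\ \text{ on }\partial D.
\end{equation}
Here $\nu>0$ is the viscosity, $\Omega\ge\nu$ is twice the angular speed, and $Ju=e_3\times u$.

The initial velocity is denoted by $u_0$. The Ekman and Rossby numbers are
\[
E=\nu/\Omega\in(0,1],\qquad \Ro=\|u_0\|_{L^2(D)}/\Omega .
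\]
Replacing $u(x,t)$ by $\Omega^{-1}u(x,t/\Omega)$, we may assume that
\begin{equation}\label{units}
\Omega=1,\qquad \nu=E,\qquad \|u_0\|_{L^2(D)}=\Ro .
\end{equation}
All theorems are stated in these units, in which the viscous time is $E^{-1}$ and the \emph{Ekman time} is $E^{-1/2}$. The letters $C$ and $c$ stand for positive constants that depend only on $D$.

The functional setting is the usual one, see \cite{CF,Temam}. Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(D)^3$, and let $H$ and $V$ be its closures in $L^2$ and in $H^1$. We use the same letters for the complexified spaces, and write
\[
\ip{u,v}=\int u\cdot\bar v\,dx,\quad |u|=\ip{u,u}^{1/2},\qquad
\iip{u,v}=\ip{\nabla u,\nabla v},\quad \|u\|=|\nabla u|.
\]
The symbol $|\cdot|$ also denotes the length of a vector. Functions on $D$ are extended by zero. The elements of $H$ are then divergence-free in all of $\R^3$. We denote by $\|u\|_{-s}$ the norm of the extension in $H^{-s}(\R^3)$.

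Let $A$ be the Stokes operator, $\mathcal P$ the orthogonal projection onto $H$, and $S=\mathcal PJ\mathcal P$. The operator $S$ is bounded and skew-adjoint. The linearization of \eqref{NSE} at zero is
\begin{equation}\label{lin}
u'+Lu=0,\qquad L=EA+S.
\end{equation}

\begin{definition}\label{LH}
A Leray--Hopf weak solution is a real-valued, weakly continuous map $u:[0,\infty)\to H$, belonging to $L^2(0,\infty;V)$, such that
\begin{equation}\label{weak}
\frac{d}{dt}\ip{u,\psi}+E\iip{u,\psi}+\ip{Ju,\psi}+\ip{(u\cdot\nabla)u,\psi}=0\quad\text{for all }\psi\in\mathcal V
\end{equation}
in the sense of distributions, and such that
\begin{equation}\label{energy}
|u(t)|^2+2E\int_{t_0}^t\|u(\tau)\|^2d\tau\le|u(t_0)|^2\quad\text{for all }t\ge t_0,
\end{equation}
for $t_0=0$ and for almost every $t_0>0$. The times $t_0$ for which \eqref{energy} holds are called good.
\end{definition}

Such solutions exist for every $u_0\in H$, by the Galerkin method. They satisfy
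\begin{equation}\label{apriori}
|u(t)|\le\Ro,\qquad \int_0^\infty\|u(t)\|^2dt\le\frac{\Ro^2}{2E}.
\end{equation}
By Poincar\'e's inequality they decay exponentially on the viscous time, so that $u\in L^1(0,\infty;V)$. The Coriolis force does no work, and is invisible in these estimates.

Without rotation, the decay was described by Foias and Saut \cite{FS84,FS87}. A nonzero solution decays at a rate equal to $\nu$ times an eigenvalue of $A$, and has a complete asymptotic expansion; see the survey \cite{FHS}. Hoang and Titi \cite{HT} obtained such expansions for rotating fluids in a periodic box, and asked how they behave as $\Omega\to\infty$. In their setting the rotation makes the coefficients oscillate, but the exponents do not depend on $\Omega$. Thus fast rotation, which does give global regularity in a periodic box \cite{BMN,KY}, does not improve the rate of decay there.

With walls, a much faster decay is expected. Greenspan and Howard \cite{GH} showed by boundary layer analysis that a fluid in an axisymmetric container adjusts to a small change of the rotation speed on the time $(\nu\Omega)^{-1/2}$. Greenspan \cite{G65,G68} developed a formal linear theory for general containers; see also \cite{BC}. Rigorous derivations of the Ekman friction are available between two plates \cite{GM,Mas,CDGG}, between rough plates \cite{GV}, in a vertical cylinder \cite{BDG}, and over certain topographies \cite{CFG}. These works identify a limit equation, which we do not attempt. They rest on the construction of accurate approximate solutions, often with an anisotropic viscosity.

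Such a construction seems out of reach in a general container. The Ekman layer degenerates at vertical walls and at critical latitudes, and internal shear layers appear \cite{Ste,G68}. Moreover, the inviscid waves may focus on attractors instead of forming modes \cite{RGV,CS}. For the linear equation \eqref{lin}, the criterion of Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} gives a decay time $o(E^{-1})$, because $S$ has no eigenvector in $V$, but it gives no rate. To our knowledge, the Ekman time has not been established in a general container, even for \eqref{lin}.

\medskip
\noindent\textbf{The results.} In the original variables they read as follows. The first three hold in every Lipschitz container.

\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every Leray--Hopf weak solution satisfies
\[
\int_0^\infty\|u(t)\|_{-6}^2\,dt\le C\Big(\frac1{\sqrt{\nu\Omega}}+\frac{|u_0|}{\nu\Omega}\Big)|u_0|^2 .
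\]
Hence the large scales decay on the Ekman time whenever $\Ro\lesssim\sqrt E$. This includes $\Omega\to\infty$ with $\nu$ and $u_0$ fixed. It also includes the scaling $\nu\sim1/\Omega$ of Ekman layer theory, in which the nonlinear term is as strong as the wall friction.

\item Every Leray--Hopf weak solution, of any size, satisfies
\[
|u(t)|\le2|u_0|\,e^{-c\,\nu^{3/4}\Omega^{1/4}(t-T_0)},\qquad T_0=C\nu^{-1}\Ro^{1/5}.
\]

\item The solutions of the linearized equations satisfy
\[
|u(t)|\le C\big(1+\sqrt{\nu\Omega}\,t\big)^{-1/2}\|u_0\|_{H^1(D)} .
\]
The datum need not vanish on the wall, so the classical spin-down experiment is covered.

\item The Ekman time in (a) and (c) is optimal in every axisymmetric container. On the other hand, the Ekman rate is false in (b): in a circular cylinder, some linear solutions keep half of their norm up to the time $c\,\nu^{-2/3}\Omega^{-1/3}$.
\end{enumerate}

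The idea is that Poincar\'e waves would leave the container quickly if there were no wall. The wall can hold them back only through the velocity in a thin layer. By the no-slip condition, that velocity is controlled by the dissipation. In this way the dissipation controls the whole flow, and we never need to know what the boundary layer looks like. The use of a cut-off together with a Hardy-type inequality follows Kato's work on the inviscid limit \cite{Kato}.

Three questions remain open. We do not prove the Ekman time for the total energy of the nonlinear flow. By (b) and (d), the best uniform decay time valid in all containers lies between $E^{-2/3}$ and $E^{-3/4}$, and we do not determine it. Finally, we do not prove global regularity, but only that singularities are confined to a short initial interval.

Section \ref{tools} collects the tools. Statement (a) is Theorem \ref{large} in section \ref{largesec}, and (b) is part of Theorem \ref{total} in section \ref{totalsec}. In section \ref{linsec} we prove (c), and we bound from below the real parts of the eigenvalues of $L$. Section \ref{special} contains the special solutions in (d). A geometric lemma is proved in Appendix \ref{app}.

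\section{Cut-offs, negative norms and their properties}\label{tools}

\subsection{Properties of the wall layer}

Let $d(x)=\dist(x,\R^3\setminus D)$ and, for $\ell>0$,
\[
\Gamma_\ell=\{x\in D: d(x)<6\ell\}.
\]
The following lemma contains all that we use about the geometry, apart from the Sobolev extension theorem.

\begin{lemma}\label{layer}
There is $\ell_0\in(0,1)$ with the following property. For $0<\ell\le\ell_0$ we have $\meas\Gamma_\ell\le C\ell$, and there is a linear map $T_\ell:V\to H^1(\R^3)^3$ such that
\[
\dv T_\ell v=0,\qquad T_\ell v=0\text{ on }\{d<6\ell\},\qquad |T_\ell v-v|\le C\ell\|v\|.
\]
Consequently, for all $v\in V$,
\begin{equation}\label{hardy}
\int_{\Gamma_\ell}|v|^2dx\le C\ell^2\|v\|^2,\qquad \int_{\Gamma_\ell}|v|\,dx\le C\ell^{3/2}\|v\|.
\end{equation}
\end{lemma}

The construction is a standard one, see for instance \cite{EG}. We give it in Appendix \ref{app}.

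Fix a smooth radial function $\rho\ge0$ with integral one and support in the unit ball. Set $\rho_\ell(x)=\ell^{-3}\rho(x/\ell)$ and $f_\ell=\rho_\ell*f$. For $v\in V$ and $\ell\le\ell_0$,
\begin{equation}\label{moll}
|v_\ell-v|\le\ell\|v\|,\qquad\text{and hence}\qquad \int_{\Gamma_\ell}|v_\ell|^2dx\le C\ell^2\|v\|^2.
\end{equation}
Our cut-off function is
\[
\chi=\rho_\ell*\mathbf 1_{\{d>3\ell\}} .
\]
It vanishes on $\{d<2\ell\}$, equals $1$ on $\{d>4\ell\}$, and satisfies $|\nabla^j\chi|\le C\ell^{-j}$ for $j=0,1,2$.

\subsection{Negative norms and circular polarization}

For $v\in H$ and $\zeta\in\C^3$, set
\[
\widetilde v(\zeta)=\int_D v(x)e^{i\zeta\cdot x}dx.
\]
The dot product is bilinear. Since $v$ is divergence-free, $\zeta\cdot\widetilde v(\zeta)=0$. We shall use the shifted lattice $\Lambda=(\Z+\frac12)^3$. Writing $\xi_h=(\xi_1,\xi_2)$, we have
\begin{equation}\label{shift}
|\xi_h|^2\ge\tfrac12,\qquad|\xi_3|\ge\tfrac12\qquad\text{for all }\xi\in\Lambda.
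\end{equation}
The use of a shifted lattice to avoid the zeros of a complex symbol is borrowed from H\"ahner \cite{Hah}.

\begin{lemma}\label{series}
Let $s\in\{1,6\}$ and $\tau\in\{0,\frac12\}$. For all $v\in H$,
\[
\|v\|_{-s}^2\le C\sum_{\xi\in\Lambda}|\xi|^{-2s}\,|\widetilde v(\xi+i\tau e_3)|^2 .
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\eta$ equal to $1$ on the unit ball and compactly supported in $(-\pi,\pi)^3$. The functions $e^{i\xi\cdot x}$, $\xi\in\Lambda$, form an orthogonal basis of $L^2$ on this cube. Given $g\in H^s(\R^3)^3$, write $\eta ge^{\tau x_3}=\sum g_\xi e^{i\xi\cdot x}$. Integration by parts gives $\sum|\xi|^{2s}|g_\xi|^2\le C\|g\|^2_{H^s}$. Since $\int v\cdot g\,dx=\sum g_\xi\cdot\widetilde v(\xi+i\tau e_3)$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Let $e_\pm=(e_1\mp ie_2)/\sqrt2$, so that $Je_\pm=\pm ie_\pm$. Write $v=v_+e_++v_-e_-+v_3e_3$, and define
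\[
\sigma(v)=\im\ip{Jv,v}=|v_+|^2-|v_-|^2.
\]
For $\kappa\in[-1,1]$, set
\begin{equation}\label{Qdef}
Q_\kappa(v)=|v|^2+\kappa\sigma(v)=(1+\kappa)|v_+|^2+(1-\kappa)|v_-|^2+|v_3|^2\ge(1-|\kappa|)|v|^2 .
\end{equation}
This form degenerates at $\kappa=\pm1$. On divergence-free fields, the degeneracy costs only one derivative.

\begin{lemma}\label{polar}
For all $v\in H$ and $\kappa\in[-1,1]$,
\[
\|v\|_{-1}^2+|v_3|^2\le CQ_\kappa(v).
\]
\end{lemma}

\begin{proof}
Suppose that $\kappa\le0$; the other case is symmetric. Then $|v_-|^2+|v_3|^2\le Q_\kappa(v)$. For $\xi\in\Lambda$, the relation $\xi\cdot\widetilde v(\xi)=0$ reads
\[
(\xi_1-i\xi_2)\widetilde v_++(\xi_1+i\xi_2)\widetilde v_-+\sqrt2\,\xi_3\widetilde v_3=0.
\]
By \eqref{shift}, it gives $|\widetilde v_+|\le|\widetilde v_-|+2|\xi||\widetilde v_3|$. Now apply Lemma \ref{series} with $s=1$, $\tau=0$, and Parseval's identity.
\end{proof}

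\subsection{Bounded solutions of certain linear ODEs}

\begin{lemma}\label{ode}
Let $z\in\C$ with $m=|\re z|>0$. Let $y$ be a bounded solution of $y'+zy=F_1+F_2$ on $[0,\infty)$, where $F_1\in L^2(0,\infty)$ and $F_2\in L^1(0,\infty)$. Then $y=y_1+y_2$ with
\[
\|y_1\|_{L^2}\le m^{-1/2}|y(0)|+m^{-1}\|F_1\|_{L^2},\qquad \|y_2\|_{L^1}\le m^{-1}\|F_2\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $F=F_1+F_2$. If $\re z>0$, then $y(t)=e^{-zt}y(0)+\int_0^te^{-z(t-\tau)}F(\tau)d\tau$. If $\re z<0$, then the boundedness of $y$ gives $y(t)=-\int_t^\infty e^{z(\tau-t)}F(\tau)d\tau$. In both cases, let $y_2$ be the contribution of $F_2$ and use Young's convolution inequality.
\end{proof}

\section{The case of large scales}\label{largesec}

Our first main result is the spin-down law for the nonlinear equations.

\begin{theorem}\label{large}
Every Leray--Hopf weak solution satisfies
\begin{equation}\label{largeest}
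\int_0^\infty\|u(t)\|_{-6}^2\,dt\le C\Big(\frac1{\sqrt E}+\frac{\Ro}{E}\Big)|u_0|^2 .
\end{equation}
\end{theorem}

The proof tests the equations with Poincar\'e waves that grow exponentially in $x_3$. Since $D$ is bounded, this growth is harmless. Its effect is that the frequencies of the waves are no longer real.

\begin{proof}
Let $\ell=\sqrt E$. If $\ell>\ell_0$, then \eqref{largeest} follows from \eqref{apriori} and Poincar\'e's inequality. So assume $\ell\le\ell_0$, and write $\Gamma=\Gamma_\ell$.

\medskip
(a) \emph{The test waves.} Fix $\xi\in\Lambda$ and let $\zeta=\xi+\frac i2e_3$. Then $\zeta\cdot\zeta=|\xi|^2-\frac14+i\xi_3$. Since $|\xi|^2\ge\frac34$,
\[
\tfrac23|\xi|^2\le|\zeta\cdot\zeta|\le|\zeta|^2\le\tfrac43|\xi|^2 .
\]
Let $k$ be either square root of $\zeta\cdot\zeta$, and let $\omega=\zeta_3/k$. Then $|\omega|^2\le2$ and $\omega^2=1-|\xi_h|^2/(\zeta\cdot\zeta)$. By \eqref{shift}, $|\xi_h|^2|\xi_3|\ge c|\xi|$. Therefore
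\begin{equation}\label{imom}
|\im\omega|\ge\frac{|\im(\omega^2)|}{2|\omega|}=\frac{|\xi_h|^2|\xi_3|}{2|\omega|\,|\zeta\cdot\zeta|^2}\ge c|\xi|^{-3}.
\end{equation}

Let $h\in\C^3$ satisfy $i\zeta\times h=kh$ and $|h|\le1$. The field $\varphi=he^{i\zeta\cdot x}$ satisfies $\curl\varphi=k\varphi$. On $D$ we have $|\varphi|\le2$ and $|\nabla\varphi|\le C|\xi|$. Define
\[
\psi=k^{-1}\curl(\chi\varphi)=\chi\varphi+k^{-1}\nabla\chi\times\varphi\in\mathcal V.
\]
Pointwise on $D$,
\begin{equation}\label{psib}
|\psi-\varphi|\le C\ell^{-1}\mathbf 1_\Gamma,\qquad|\nabla\psi|\le C|\xi|+C\ell^{-2}\mathbf 1_\Gamma .
\end{equation}
Set
\[
a(t)=\int u(t)\cdot\varphi\,dx=h\cdot\widetilde u(\zeta,t),\qquad y(t)=\int u(t)\cdot\psi\,dx.
\]
By \eqref{apriori}, \eqref{psib} and Lemma \ref{layer},
\begin{equation}\label{ay}
|a|\le C\,\Ro,\qquad|y|\le C\ell^{-1/2}\Ro,\qquad|a-y|\le C\ell^{1/2}\|u\|.
\end{equation}

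\medskip
(b) \emph{An ODE for $y$.} Since $\curl(Ju)=-\partial_3u$,
\[
\int Ju\cdot\psi\,dx=k^{-1}\int u\cdot\partial_3(\chi\varphi)\,dx
=i\omega\int u\cdot\chi\varphi\,dx+k^{-1}\int\partial_3\chi\;u\cdot\varphi\,dx.
\]
By \eqref{hardy}, the right-hand side differs from $i\omega y$ by at most $C\ell^{1/2}\|u\|$. For the viscous term, \eqref{psib} and $E=\ell^2$ give
\[
E\|u\|\|\psi\|\le C\ell^2\big(|\xi|+\ell^{-3/2}\big)\|u\|\le C|\xi|\ell^{1/2}\|u\|.
\]
For the nonlinear term, we integrate by parts and use \eqref{psib} and \eqref{hardy}:
\[
\Big|\int(u\cdot\nabla)u\cdot\psi\,dx\Big|\le C|\xi||u|^2+C\ell^{-2}\int_\Gamma|u|^2dx\le C|\xi|\|u\|^2 .
\]
Hence \eqref{weak} yields
\[
y'+i\omega y=F_1+F_2,\qquad|F_1|\le C|\xi|\ell^{1/2}\|u\|,\qquad|F_2|\le C|\xi|\|u\|^2 .
\]

\medskip
(c) \emph{The estimate for one wave.} Apply Lemma \ref{ode} with $z=i\omega$, and write $a=a_1+y_2$, where $a_1=y_1+(a-y)$. By \eqref{apriori}, \eqref{imom} and \eqref{ay},
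\[
\|a_1\|_{L^2}^2\le C|\xi|^3\frac{\Ro^2}{\ell}+C|\xi|^8\ell\,\frac{\Ro^2}{E}\le C|\xi|^8\frac{\Ro^2}{\sqrt E},
\qquad\|y_2\|_{L^1}\le C|\xi|^4\frac{\Ro^2}{E}.
\]
From $|a|^2\le|a||a_1|+|a||y_2|$ we get $|a|^2\le|a_1|^2+2|a||y_2|$. Using $|a|\le C\,\Ro$ in the last term, we find
\begin{equation}\label{onewave}
\int_0^\infty|h\cdot\widetilde u(\zeta,t)|^2dt\le C|\xi|^8\Big(\frac1{\sqrt E}+\frac{\Ro}{E}\Big)\Ro^2 .
\end{equation}

\medskip
(d) \emph{Summation.} Given a coordinate vector $b$, put
\[
b^\perp=b-k^{-2}(\zeta\cdot b)\zeta,\qquad h_\pm=\tfrac12\big(b^\perp\pm ik^{-1}\zeta\times b\big).
\]
Then $i\zeta\times h_\pm=\pm kh_\pm$ and $|h_\pm|\le C$. Since $\zeta\cdot\widetilde u=0$, we have $b\cdot\widetilde u=h_+\cdot\widetilde u+h_-\cdot\widetilde u$. So \eqref{onewave}, applied with both square roots, holds for $|\widetilde u(\zeta,t)|^2$ as well. We multiply it by $|\xi|^{-12}$ and sum over $\Lambda$. As $\sum|\xi|^{-4}<\infty$, Lemma \ref{series} gives \eqref{largeest}.
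\end{proof}

\begin{remark}
The index $6$ has no significance. For $0<s\le6$ we have $\|u\|_{-s}\le\|u\|_{-6}^{s/6}|u|^{1-s/6}$. Thus, when $u_0\ne0$ and $\Ro\le\sqrt E$,
\[
\int_0^\infty\big(\|u(t)\|_{-s}/|u_0|\big)^{12/s}dt\le CE^{-1/2}.
\]
The flow therefore decays on the Ekman time in every negative Sobolev norm.
\end{remark}

\section{The case of the total energy}\label{totalsec}

The next theorem controls stronger norms, and places no restriction on the Reynolds number $\Ro/E$.

\begin{theorem}\label{total}
Every Leray--Hopf weak solution satisfies
\begin{align}
\label{Hm1}\int_0^\infty\big(\|u(t)\|_{-1}^2+|u_3(t)|^2\big)dt&\le C\,\frac{E^{1/2}+\Ro^{2/5}}{E}\,|u_0|^2,\\
\label{L2}\int_0^\infty|u(t)|^2dt&\le C\,\frac{E^{1/4}+\Ro^{1/5}}{E}\,|u_0|^2,
\end{align}
and, for all $t\ge0$,
\begin{equation}\label{expo}
|u(t)|\le2|u_0|\,e^{-cE^{3/4}(t-T_0)},\qquad\text{where }T_0=C\,\Ro^{1/5}/E.
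\end{equation}
The solutions of the linear equation \eqref{lin} satisfy the same estimates with $\Ro$ replaced by $0$.
\end{theorem}

Before the proof, we record a consequence for regularity. As usual, a solution is called regular on an interval if it is continuous there with values in $V$.

\begin{corollary}\label{reg}
Suppose that $\partial D$ is smooth and $E\le c$. Then every Leray--Hopf weak solution is regular on $[T_*,\infty)$, where
\[
T_*=T_0+CE^{-3/4}\log\big(2+\Ro/E^3\big).
\]
In the original variables, with $\nu$ and $u_0$ fixed, this time is $O(\Omega^{-1/5})$ as $\Omega\to\infty$.
\end{corollary}

\begin{proof}
By \eqref{expo}, there is a good time $t_1\le T_*-1$ with $|u(t_1)|\le E^3$. Then $\int_{t_1}^\infty\|u\|^2dt\le E^5/2$, so there is a good time $t_2\in(t_1,t_1+1)$ with $\|u(t_2)\|^2\le E^5$. By local existence and weak-strong uniqueness \cite{CF,Temam}, $u$ is regular from $t_2$ on, as long as $\|u\|$ stays bounded. Testing with $Au$ gives the usual inequality
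\[
\frac d{dt}\|u\|^2\le CE^{-1}|u|^2+CE^{-3}\|u\|^6 .
\]
As long as $\|u\|\le1$, integration yields $\|u(t)\|^2\le E^5+CE^{-3}E^5$. This is less than $\frac12$ when $E$ is small. Hence $\|u\|\le1$ on $[t_2,\infty)$.
\end{proof}

Theorem \ref{total} rests on a multiplier estimate in the spirit of Morawetz \cite{Mor}. The multiplier is suggested by a classical fact: Poincar\'e waves that travel upward and downward carry helicities of opposite signs \cite{Mof}. The moment $\int x_3\,u\cdot\curl u\,dx$ should thus drift in one direction, unless the wall intervenes.

For $\lambda\in\R$, define
\[
\kappa(\lambda)=\lambda\ \text{ if }|\lambda|\le1,\qquad\kappa(\lambda)=1/\lambda\ \text{ if }|\lambda|>1.
\]

\begin{proposition}\label{key}
Let $0<\ell\le\ell_0$ and $\lambda,\varepsilon\in\R$. Suppose that $v\in V$ and $f\in L^1(D)^3$ satisfy
\begin{equation}\label{stat}
\ip{(i\lambda+J)v,\psi}+\varepsilon\iip{v,\psi}=\ip{f,\psi}\quad\text{for all }\psi\in\mathcal V.
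\end{equation}
Then
\begin{equation}\label{keyest}
Q_{\kappa(\lambda)}(v)\le C\Big(\ell+\frac{|\varepsilon|}{\ell}\Big)\|v\|^2+C\,\frac{|f_\ell|\,\|v\|}{1+|\lambda|}.
\end{equation}
\end{proposition}

\begin{proof}
Set $w=v_\ell$. Let $\Theta\in L^2(\R^3)^3$ be divergence-free and vanish on $\{d<2\ell\}$. Then $\psi=\rho_\ell*\Theta$ belongs to $\mathcal V$, and $\|\psi\|\le C\ell^{-1}|\Theta|$. Using this $\psi$ in \eqref{stat}, and moving the convolution to the other factor, we obtain
\begin{equation}\label{tested}
|\ip{(i\lambda+J)w,\Theta}|\le\big(C|\varepsilon|\ell^{-1}\|v\|+|f_\ell|\big)|\Theta|.
\end{equation}
We make two choices of $\Theta$.

\medskip
\textbf{Case $|\lambda|\le1$.} Let $\phi=x_3\chi$ and $\Theta=\curl(\phi w)$. We have $\nabla\phi=e_3$ on $D\setminus\Gamma_\ell$ and $|\nabla\phi|\le C/\ell$ on $\Gamma_\ell$. By \eqref{moll}, $|\Theta|\le C\|v\|$.

Since $\curl(Jw)=-\partial_3w$,
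\[
2\re\ip{Jw,\Theta}=-2\re\int\phi\,\partial_3w\cdot\bar w\,dx=\int\partial_3\phi\,|w|^2dx .
\]
Next, let $I=\ip{w,\Theta}$. Integrating by parts gives $I=\ip{\phi\curl w,w}$. Expanding the curl in $\Theta$ instead gives $I=\bar I-\ip{\nabla\phi\times w,w}$. Hence
\[
2\re(i\lambda I)=-2\lambda\im I=\lambda\im\ip{\nabla\phi\times w,w}.
\]
Adding the two identities,
\begin{equation}\label{morawetz}
2\re\ip{(i\lambda+J)w,\Theta}=\int\partial_3\phi\,|w|^2dx+\lambda\im\ip{\nabla\phi\times w,w}.
\end{equation}
By \eqref{moll}, the layer $\Gamma_\ell$ contributes at most $C\ell\|v\|^2$ to the right-hand side. On $D\setminus\Gamma_\ell$ we replace $w$ by $v$, at a cost of at most $C\ell\|v\||v|\le C\ell\|v\|^2$. By \eqref{hardy}, we may then restore the integration over $\Gamma_\ell$, with $e_3$ in place of $\nabla\phi$. Thus the right-hand side of \eqref{morawetz} differs from
\[
|v|^2+\lambda\sigma(v)=Q_{\kappa(\lambda)}(v)
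\]
by at most $C\ell\|v\|^2$. Together with \eqref{tested}, this proves \eqref{keyest}.

\medskip
\textbf{Case $|\lambda|>1$.} Let $\Theta=T_\ell v$. Then $|\Theta|\le C\|v\|$. Both $w$ and $\Theta$ lie within $C\ell\|v\|$ of $v$ in $L^2$. Hence $\im\ip{(i\lambda+J)w,\Theta}$ differs from
\[
\lambda|v|^2+\sigma(v)=\lambda Q_{\kappa(\lambda)}(v)
\]
by at most $C|\lambda|\ell\|v\|^2$. Dividing by $|\lambda|$ and using \eqref{tested}, we obtain \eqref{keyest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{total}]
(a) Let $\ell=E^{1/2}+\Ro^{2/5}$ and $\mathcal D=\int_0^\infty\|u\|^2dt\le\Ro^2/E$. If $\ell>\ell_0$, then \eqref{Hm1} follows from Poincar\'e's inequality. Assume $\ell\le\ell_0$.

Let $N=(u\cdot\nabla)u$, and denote the Fourier transform in time by
\[
\widehat u(\lambda)=\int_0^\infty e^{-i\lambda t}u(t)\,dt.
\]
Recall that $u\in L^1(0,\infty;V)$, and note that $N\in L^1(0,\infty;L^1(D)^3)$. By \eqref{weak}, for each $\lambda\in\R$ the field $v=\widehat u(\lambda)$ satisfies \eqref{stat} with $\varepsilon=E$ and $f=u_0-\widehat N(\lambda)$. Moreover,
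\[
|N_\ell(t)|\le\|\rho_\ell\|_{L^2}\|N(t)\|_{L^1}\le C\ell^{-3/2}\Ro\,\|u(t)\|\le C\ell\|u(t)\|.
\]
Since $E/\ell\le\ell$, Proposition \ref{key} and Lemma \ref{polar} give
\[
\|\widehat u\|_{-1}^2+|\widehat u_3|^2\le C\ell\|\widehat u\|^2+C|\widehat N_\ell|\,\|\widehat u\|+C\,\frac{\Ro\,\|\widehat u\|}{1+|\lambda|}.
\]
We integrate in $\lambda$, and use the Cauchy--Schwarz inequality and Plancherel's theorem for functions with values in a Hilbert space. The result is
\[
\int_0^\infty\big(\|u\|_{-1}^2+|u_3|^2\big)dt\le C\ell\,\mathcal D+C\,\Ro\,\mathcal D^{1/2}\le C\,\frac{\ell\,\Ro^2}{E}.
\]
This is \eqref{Hm1}.

\medskip
(b) For $v\in V$ we have $|v|^2\le C\|v\|_{-1}\|v\|$. So \eqref{L2} follows from \eqref{Hm1}, \eqref{apriori} and the Cauchy--Schwarz inequality in time. Let $C_1$ be the constant in \eqref{L2}.

\medskip
(c) Assume $u_0\neq0$. Let $t_0$ be a good time and suppose $|u(t_0)|\le r$ with $r>0$. Then $u(t_0+\cdot)$ is a Leray--Hopf weak solution, to which \eqref{L2} applies. Hence there is a good time $t_1$ such that
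\[
t_0<t_1\le t_0+8C_1E^{-1}\big(E^{1/4}+r^{1/5}\big),\qquad|u(t_1)|\le r/2.
\]
We start from $t_0=0$ and $r=\Ro$, and iterate. Since $\sum_{j\ge0}2^{-j/5}<8$, we obtain good times
\[
t_n\le8C_1nE^{-3/4}+64C_1\Ro^{1/5}/E\qquad\text{with}\qquad|u(t_n)|\le2^{-n}|u_0|.
\]
By \eqref{energy}, $|u(t)|\le2^{-n}|u_0|$ for all $t\ge t_n$. This proves \eqref{expo}.

For the linear equation, the term $N$ is absent and we take $\ell=E^{1/2}$.
\end{proof}

\section{The case of the linearized equations}\label{linsec}

For the linear equation, the energy of a given initial state decays on the Ekman time. The reason is that Proposition \ref{key} degenerates only near the frequencies $\lambda=\pm1$, and that a datum in $H^1$ has little energy at those frequencies.

\begin{theorem}\label{linthm}
\begin{enumerate}[label={\rm(\roman*)}]
\item For all $u_0\in H\cap H^1(D)^3$ and $t\ge0$,
\begin{equation}\label{linest}
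|e^{-tL}u_0|\le C\big(1+\sqrt E\,t\big)^{-1/2}\|u_0\|_{H^1(D)}.
\end{equation}
\item For all $u_0\in H$,
\[
\lim_{T\to\infty}\ \sup_{0<E\le1}\big|e^{-TE^{-1/2}L}u_0\big|=0.
\]
\item Every eigenvalue $z$ of $L$ satisfies $|\im z|\le1$ and
\[
\re z\ge c\max\big\{E^{3/4},\,(1-|\im z|)E^{1/2}\big\}.
\]
\end{enumerate}
\end{theorem}

Part (iii) should be compared with the periodic case \cite{HT}. There, the real parts of the eigenvalues of $L$ are $E$ times the eigenvalues of $A$.

\begin{proof}
Let $\delta=\sqrt E$. If $\delta>\ell_0$, the estimates follow from Poincar\'e's inequality. So assume $\delta\le\ell_0$. The resolvent $R(z)=(L+z)^{-1}$ is holomorphic and bounded on the half-plane $\re z\ge0$. We write $R=R(i\lambda)$ and
\[
\gamma(\lambda)=1-|\kappa(\lambda)|.
\]
The function $\gamma$ is $1$-Lipschitz and satisfies $\gamma(\lambda)\ge\frac12\min\{1,\big||\lambda|-1\big|\}$.

\medskip
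(a) \emph{A resolvent estimate.} For $f\in H$ we have $E\|Rf\|^2=\re\ip{Rf,f}=E\|R^*f\|^2$. Define
\[
q_f(\lambda)=E\|Rf\|^2+\frac{|f|^2}{1+\lambda^2}.
\]
By Plancherel's theorem and the energy equality for \eqref{lin},
\begin{equation}\label{mass}
\int_\R q_f\,d\lambda=2\pi E\int_0^\infty\|e^{-tL}f\|^2dt+\pi|f|^2=2\pi|f|^2.
\end{equation}
The field $Rf$ solves \eqref{stat} with $\varepsilon=E$. The field $R^*f$ solves \eqref{stat} with $\varepsilon=-E$ and right-hand side $-f$. We apply Proposition \ref{key} with $\ell=\delta$, and use \eqref{Qdef} and Young's inequality. This gives
\begin{equation}\label{resolvent}
\gamma(\lambda)\big(|Rf|^2+|R^*f|^2\big)\le C\delta^{-1}q_f(\lambda).
\end{equation}

\medskip
(b) \emph{The energy near the frequencies $\pm1$.} Let $u_0\in H\cap H^1(D)^3$ and $0<s\le\frac12$. We claim that
\begin{equation}\label{edge}
\int_\R\frac{q_{u_0}(\lambda)}{(\gamma(\lambda)+s)^2}\,d\lambda\le\frac Cs\,\|u_0\|_{H^1(D)}^2 .
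\end{equation}
Let $m(z)=\ip{R(z)u_0,u_0}$. For $z=s\pm i$ and $v=R(z)u_0$, we have
\[
\overline{m(z)}=\ip{(L+z)v,v}=E\|v\|^2+s|v|^2\pm iQ_{\pm1}(v).
\]
Hence $Q_{\pm1}(v)\le|m(z)|$. Extending $u_0$ to an element of $H^1(\R^3)^3$ and using Lemma \ref{polar}, we get
\[
|m(z)|\le C\|u_0\|_{H^1(D)}\|v\|_{-1}\le C\|u_0\|_{H^1(D)}|m(z)|^{1/2}.
\]
Thus $|m(s\pm i)|\le C\|u_0\|^2_{H^1(D)}$. Poisson's formula for the bounded harmonic function $\re m$ now yields
\[
\int_\R\frac{E\|Ru_0\|^2}{s^2+(\lambda\mp1)^2}\,d\lambda=\frac\pi s\re m(s\pm i)\le\frac Cs\,\|u_0\|^2_{H^1(D)}.
\]
Finally,
\[
\frac1{(\gamma(\lambda)+s)^2}\le C+\sum_\pm\frac{C}{s^2+(\lambda\mp1)^2}.
\]
The last two inequalities and \eqref{mass} prove \eqref{edge}. The second term in $q_{u_0}$ is handled by direct integration.

\medskip
(c) \emph{Proof of {\rm(i)} and {\rm(ii)}.} Since $e^{-tL}$ is a contraction, we may assume $\delta t\ge2$. Set $s=1/(\delta t)$. Let $g\in H$ with $|g|=1$, and define
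\[
F(\lambda)=\ip{(R+R^*)u_0,g}=2E\iip{Ru_0,Rg}.
\]
This is the Fourier transform of the continuous, integrable function equal to $\ip{e^{-\tau L}u_0,g}$ for $\tau\ge0$ and to $\ip{e^{\tau L^*}u_0,g}$ for $\tau<0$. We have
\[
|F|\le2\sqrt{q_{u_0}q_g},\qquad|F'|\le|Ru_0||R^*g|+|R^*u_0||Rg|\le\frac{C}{\delta\gamma}\sqrt{q_{u_0}q_g},
\]
where the last step uses \eqref{resolvent}. In particular, $F$ is integrable, and
\[
2\pi\ip{e^{-tL}u_0,g}=\int_\R e^{i\lambda t}(1-\theta)F\,d\lambda+\int_\R e^{i\lambda t}\theta F\,d\lambda,\qquad\theta=\min\{1,\gamma/s\}.
\]
The cut-off $\theta$ satisfies
\[
1-\theta\le\frac{2s}{\gamma+s},\qquad|\theta'|\le\frac2{\gamma+s},\qquad\frac\theta\gamma\le\frac2{\gamma+s}.
\]
We integrate by parts once in the second integral. Using \eqref{mass} and \eqref{edge}, we obtain
\[
|\ip{e^{-tL}u_0,g}|\le C\Big(s+\frac1{\delta t}\Big)\int_\R\frac{\sqrt{q_{u_0}q_g}}{\gamma+s}\,d\lambda\le Cs^{1/2}\|u_0\|_{H^1(D)}.
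\]
This proves \eqref{linest}. Part (ii) follows because $V$ is dense in $H$ and $e^{-tL}$ is a contraction.

\medskip
(d) \emph{Proof of {\rm(iii)}.} Let $Lv=zv$ with $|v|=1$. Then $\re z=E\|v\|^2$ and $\im z=\sigma(v)\in[-1,1]$. The linear version of \eqref{expo} gives $\re z\ge cE^{3/4}$. Next, take $\lambda=-\im z$ and $f=(\re z)v$, so that $Rf=v$. By \eqref{resolvent},
\[
1-|\im z|\le C\delta^{-1}\big(\re z+(\re z)^2\big).
\]
This gives the remaining bound if $\re z\le1$. If $\re z>1$, that bound is trivial.
\end{proof}

\section{Some special solutions}\label{special}

We first consider the classical experiment. The container is axisymmetric, and the fluid is initially in rigid rotation at a slightly different speed from that of the container. Let $b(x)=e_3\times x$, and let
\[
M(t)=\ip{u(t),b}
\]
be the relative angular momentum.

\begin{theorem}\label{rigid}
Suppose that $D$ is invariant under the rotations about the $x_3$-axis. Let $u_0$ be a nonzero multiple of $b$, and assume $E\le c$ and $\Ro\le c\sqrt E$. Then every Leray--Hopf weak solution satisfies $|M(t)|\ge\frac12|M(0)|$ for $0\le t\le cE^{-1/2}$, and
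\[
cE^{-1/2}\le\int_0^\infty\Big(\frac{M(t)}{M(0)}\Big)^2dt\le CE^{-1/2}.
\]
The same is true for the solution of \eqref{lin}, with no condition on $\Ro$.
\end{theorem}

\begin{proof}
The cut-off $\chi$ is axisymmetric, so $\psi=\chi b$ belongs to $\mathcal V$. Letting $\ell\to0$ shows that $b\in H$. Now take $\ell=\sqrt E\le\ell_0$. Then $|\psi-b|\le C\ell^{1/2}$ and $\|\psi\|\le C\ell^{-1/2}$.

We estimate the terms in \eqref{weak}. The viscous term is at most $C\ell^{3/2}\|u\|$. Next, $J\psi=-\chi x_h$, where $x_h=(x_1,x_2,0)$ is a gradient. By \eqref{hardy},
\[
|\ip{Ju,\psi}|=|\ip{u,(1-\chi)x_h}|\le C\ell^{3/2}\|u\|.
\]
Finally, $(u\cdot\nabla)b\cdot u=Ju\cdot u=0$. Hence
\[
|\ip{(u\cdot\nabla)u,\psi}|=\Big|\int(u\cdot\nabla\chi)(u\cdot b)\,dx\Big|\le C\ell\|u\|^2 .
\]
Integrating \eqref{weak} in time and using \eqref{apriori}, we get
\[
|M(t)-M(0)|\le C|u_0|\Big(E^{1/4}+\big(\sqrt E\,t\big)^{1/2}+\frac{\Ro}{\sqrt E}\Big).
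\]
Since $|M(0)|=|b||u_0|$, the lower bounds follow. The upper bound follows from Theorem \ref{large}, because $|M(t)|\le C\|u(t)\|_{-6}$. In the linear case, the terms containing $\Ro$ are absent, and the upper bound follows from the linear version of \eqref{Hm1}.
\end{proof}

Our second example shows that the loss of a derivative in Lemma \ref{polar} reflects a real effect. Waves with frequency close to $1$ and short vertical wavelength feel the walls only weakly. The balance between wall friction and interior friction that produces the exponent below can be seen in the formal decay rates of the modes of a cylinder; see \cite{KB}.

\begin{theorem}\label{cylinder}
Let $D=\{x_1^2+x_2^2<a^2,\ 0<x_3<h\}$ and $E\le c$. Then
\[
\|e^{-tL}\|_{\mathcal L(H)}\ge\tfrac12\qquad\text{for }0\le t\le cE^{-2/3}.
\]
In particular, no estimate $\|e^{-tL}\|_{\mathcal L(H)}\le Ce^{-cE^\beta t}$ with $\beta<2/3$ holds uniformly in $E$.
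\end{theorem}

\begin{proof}
(a) \emph{An inviscid mode.} We use cylindrical coordinates $(r,\vartheta,z)$, and denote the Bessel functions by $\mathsf J_0$ and $\mathsf J_1$. Fix $\alpha>0$ with $\mathsf J_1(\alpha a)=0$. Choose $k\in(\pi/h)\N$ with $E^{-1/6}\le k\le2E^{-1/6}$, and set
\[
\lambda=\frac{k}{\sqrt{k^2+\alpha^2}},\qquad\mu=\frac1\lambda-\lambda=\frac{\lambda\alpha^2}{k^2}.
\]
Given functions $P(r)$ and $Z(z)$, write $P^\sharp=r^{-1}(rP)'$ and define
\[
v[P,Z]=k^{-1}\Big(-PZ'\,e_r+\frac1{i\lambda}PZ'\,e_\vartheta+P^\sharp Z\,e_3\Big).
\]
This field is divergence-free. Since $Je_r=e_\vartheta$ and $Je_\vartheta=-e_r$,
\begin{equation}\label{resid}
(i\lambda+J)v[P,Z]=ik^{-1}\big(\mu PZ'\,e_r+\lambda P^\sharp Z\,e_3\big).
\end{equation}
For $P_0=\mathsf J_1(\alpha r)$ and $Z_0=\sin kz$, we have $P_0^\sharp=\alpha\mathsf J_0(\alpha r)$. The right-hand side of \eqref{resid} is then the gradient of $\pi_0=-i\mu\alpha^{-1}\mathsf J_0(\alpha r)\cos kz$.

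\medskip
(b) \emph{The cut-off.} Let $\eta:\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$. Set
\[
P=\eta\big(k^3(a-r)\big)P_0,\qquad Z=\eta(k^2z)\,\eta\big(k^2(h-z)\big)Z_0,\qquad v=v[P,Z]\in\mathcal V.
\]
Let $\Sigma_1$ be the part of $D$ within $k^{-3}$ of the side wall, and $\Sigma_2$ the part within $k^{-2}$ of the lids. Since $P_0(a)=Z_0(0)=Z_0(h)=0$, we have $|P_0|\le Ck^{-3}$ on $\Sigma_1$ and $|Z|\le|Z_0|\le k^{-1}$ on $\Sigma_2$. It follows that
\begin{gather*}
|P/r|+|P'|+|P^\sharp|\le C,\qquad|(P^\sharp)'|\le C+Ck^3\mathbf 1_{\Sigma_1},\\
|Z'|\le Ck,\qquad|Z''|\le Ck^2+Ck^3\mathbf 1_{\Sigma_2}.
\end{gather*}
Therefore $|v|\ge c$ and $\|v\|\le Ck$.

By \eqref{resid} and the bound $\mu\le Ck^{-2}$, the residual $G=(i\lambda+J)v-\nabla\pi_0$ satisfies
\[
|G|\le Ck^{-1}\mathbf 1_{\Sigma_1}+Ck^{-2}\mathbf 1_{\Sigma_2}\quad\text{pointwise}.
\]
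We apply \eqref{hardy} with $\ell=k^{-3}$ and with $\ell=k^{-2}$. Since $E\|v\|\le Ck^{-5}$, we obtain
\[
|\ip{(L+i\lambda)v,\psi}|\le C\big(k^{-5}+k^{-1}k^{-9/2}+k^{-2}k^{-3}\big)\|\psi\|\le Ck^{-5}\|\psi\|\quad\text{for all }\psi\in V.
\]

\medskip
(c) \emph{The evolution.} The difference $y(t)=e^{-tL}v-e^{i\lambda t}v$ solves $y'+Ly=-e^{i\lambda t}(L+i\lambda)v$ with $y(0)=0$. Hence
\[
\frac12\frac d{dt}|y|^2+E\|y\|^2\le Ck^{-5}\|y\|,\qquad\text{and so}\qquad|y(t)|^2\le C\,\frac{k^{-10}}{E}\,t\le CE^{2/3}t.
\]
Thus $|e^{-tL}v|\ge\frac12|v|$ for $t\le cE^{-2/3}$. The same inequality holds for the real part or for the imaginary part of $v$, and that part can be chosen nonzero.
\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[Proof of Lemma \ref{layer}]
We first push $D$ into itself. Since $D$ is Lipschitz, there are finitely many open sets $U_j$ covering $\partial D$, unit vectors $n_j$, and numbers $c_1,r_1>0$ with the following cone property:
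\[
y+\tau n_j+z\in\overline D\quad\text{whenever}\quad y\in\overline D,\ \ \dist(y,U_j)\le r_1,\ \ 0\le\tau\le r_1,\ \ |z|\le c_1\tau.
\]
Choose nonnegative $\theta_j\in C_c^\infty(U_j)$ with $\sum\theta_j=1$ on a neighborhood $W$ of $\partial D$. Put
\[
X=\sum_j\theta_jn_j,\qquad\Phi_s(x)=x+sX(x).
\]
For small $s>0$, $\Phi_s$ is a diffeomorphism of $\R^3$, and its Jacobian matrix is $\nabla\Phi_s=I+O(s)$.

Let $x\in\overline D\cap W$ and $|z|\le c_1s$. Then
\[
\Phi_s(x)+z=x+\sum_j\theta_j(x)(sn_j+z).
\]
Adding the terms one at a time and using the cone property, we see that this point lies in $\overline D$ when $s$ is small. As $D$ is the interior of $\overline D$, it follows that $d(\Phi_s(x))\ge c_1s$. For $x\in\overline D\setminus W$ and small $s$, the same inequality is obvious. Taking $s=6\ell/c_1$, we conclude that
\[
\Phi_s(\overline D)\subset\{d\ge6\ell\}.
\]
In particular, $\meas\Gamma_\ell\le\meas D-\meas\Phi_s(D)\le C\ell$.

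For $v\in V$, define $T_\ell v$ by the Piola transformation
\[
(T_\ell v)\circ\Phi_s=(\det\nabla\Phi_s)^{-1}(\nabla\Phi_s)\,v .
\]
This field belongs to $H^1(\R^3)^3$ and vanishes outside $\Phi_s(\overline D)$. It is divergence-free, because
\[
\int T_\ell v\cdot\nabla q\,dx=\int v\cdot\nabla(q\circ\Phi_s)\,dx=0\quad\text{for all }q\in C_c^\infty(\R^3).
\]
Moreover, $|(T_\ell v)\circ\Phi_s-v|\le Cs|v|$. The identity
\[
v\circ\Phi_s-v=\int_0^s\big((\nabla v)\circ\Phi_\tau\big)X\,d\tau
\]
gives $|v\circ\Phi_s-v|\le Cs\|v\|$. By a change of variables and Poincar\'e's inequality, $|T_\ell v-v|\le C\ell\|v\|$.

Since $T_\ell v=0$ on $\Gamma_\ell$, this implies the first inequality in \eqref{hardy}. The second follows from the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
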